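\documentclass[reqno,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{notation}{Notation}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\bb}{\mathbf}
\newcommand{\cc}{\mathcal}
\newcommand{\bal}{\boldsymbol{\alpha}}
\newcommand{\bga}{\boldsymbol{\gamma}}
\DeclareMathOperator{\PR}{PR}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Campana points on complete intersections of large dimension}
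\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count Campana points of bounded height on smooth complete intersections over $\Q$. Earlier counts by the circle method were for diagonal equations. We establish the growth rate conjectured by Pieropan, Smeets, Tanimoto and V\'arilly-Alvarado, together with the Hasse principle and weak approximation, for arbitrary equations and arbitrary strict normal crossings boundaries, once the dimension is large. For fixed degree the dimension required is polynomial in the orbifold multiplicities. The main new tool is an inequality of Weyl type for forms evaluated at perfect powers, which combines Vinogradov's mean value theorem with the partition rank of tensors.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $f_1,\ldots,f_{R_0}\in\Z[x_1,\ldots,x_n]$, with $R_0\geq0$, be forms of degrees $d_1,\ldots,d_{R_0}\geq2$ that define a smooth complete intersection $X\subset\PP^{n-1}$ of dimension at least $3$. We equip $X$ with a boundary
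\begin{equation}\label{eq:D}
D=\sum_{\nu=1}^t\Big(1-\frac1{\mu_\nu}\Big)D_\nu,
\end{equation}
where the $\mu_\nu\geq2$ are integers and the $D_\nu$ are distinct prime divisors whose union has strict normal crossings. By the Lefschetz theorem each $D_\nu$ is cut out by a form $G_\nu$. An integer $x$ is called \emph{$m$-full} if $p\mid x$ implies $p^m\mid x$ for every prime $p$. Up to finitely many primes, the \emph{Campana points} of the orbifold $(X,D)$ are the primitive integer zeros $\bb x$ for which each $G_\nu(\bb x)$ is $\mu_\nu$-full. The basic example, in which the $D_\nu$ are the coordinate hyperplane sections, asks for zeros all of whose coordinates are powerful numbers.

To be precise, fix a finite set of primes $\cc S$ and a flat proper model of $X$ over the $\cc S$-integers. For $p\notin\cc S$ let $X_p$ consist of the points of $X(\Q_p)$ whose intersection multiplicity with the closure of $D_\nu$ lies in $\{0\}\cup[\mu_\nu,\infty]$ for all $\nu$. For $v\in\cc S\cup\{\infty\}$ let $X_v=X(\Q_v)$. A Campana point is a rational point lying in every $X_v$. Given the height $H$ attached to an adelic metric on $\cc O(1)$, we write $\cc N(B)$ for the number of Campana points outside the support of $D$ with $H\leq B$. The Picard group of $X$ is $\Z$, and $-(K_X+D)$ is the class of $\cc O(a)$, where
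\begin{equation}\label{eq:a}
a=n-\sum_{j=1}^{R_0}d_j-\sum_{\nu=1}^t\Big(1-\frac1{\mu_\nu}\Big)\deg G_\nu .
\end{equation}
Suppose that $a>0$, that the model is regular and that the Campana points do not form a thin set. The conjecture of Pieropan, Smeets, Tanimoto and V\'arilly-Alvarado \cite[Conj.~1.1]{PSTV} then predicts that, after the removal of a thin set, $\cc N(B)\sim\mathfrak cB^a$ for some $\mathfrak c>0$.

Most of the evidence for this conjecture comes from varieties with a large group action, such as compactifications of vector groups \cite{PSTV}, toric varieties \cite{PS} and wonderful compactifications \cite{CLTT}. The circle method was applied to a linear equation in powerful numbers by Van Valckenborgh \cite{VV}, Browning and Yamagishi \cite{BY} and Shute \cite{Shu1}. Diagonal hypersurfaces of higher degree were treated by Balestrieri, Brandes, Kaesberg, Ortmann, Pieropan and Winter \cite{BBKOPW}, and multihomogeneous diagonal ones in the recent preprint \cite{Mul}. In all these papers the additive shape of the equation reduces matters to exponential sums in one variable. Weak approximation for certain orbifolds on projective spaces and quadrics is due to Wei \cite{Wei1,Wei2}.

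For general forms, the method of Birch \cite{Bir} has been adapted to prime variables by Cook and Magyar \cite{CMa} and to friable variables by Wang \cite{Wan}. It has also been used to impose arithmetic conditions on the value of a form in unrestricted variables, by Destagnol and Sofos \cite{DS} and by Diao and Wurzinger \cite{DW}. The $m$-full numbers are much sparser than the primes, since there are only $O(B^{1/m})$ of them up to $B$. We are not aware of an asymptotic formula for the zeros of a general form with all coordinates $m$-full, even when $m=2$. The purpose of this paper is to supply one, and to prove the conjecture for all orbifolds of the above type whose dimension is large enough.

\subsection{Summary of our results}
Let $\ell$ be the dimension of the space spanned by those $G_\nu$ that are linear, and put
\[
R=R_0+t-\ell .
\]
Thus $R$ is just the codimension of $X$ when the boundary consists of coordinate hyperplane sections, even if all $n$ of them occur.

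\begin{theorem}\label{thm:main}
For every $d\in\N$ there is a constant $C_d$ with the following property. Assume that the forms $f_j$ and $G_\nu$ have degree at most $d$, that $\mu_\nu\leq m$ for all $\nu$, where $m\in\N$, and that
\[
n\geq\big((R+2)m\big)^{C_d}.
\]
Then for every choice of $\cc S$, of the model and of the adelic metric, there is $\mathfrak c\geq0$ such that
\[
\cc N(B)=(\mathfrak c+o(1))B^a\qquad(B\to\infty).
\]
If every $X_v$ is non-empty then $\mathfrak c>0$ and the Campana points are dense in $\prod_vX_v$.
\end{theorem}

In particular the conjectured growth rate holds, and only the boundary has to be removed. The bound for $n$ must grow with $m$: for a hypersurface of degree $d$ with multiplicity $m$ along all coordinate hyperplanes, the condition $a>0$ reads $n>md$. The exponent $C_d$ is effective but very large, and for diagonal hypersurfaces the result of \cite{BBKOPW}, which needs about $(md)^2$ variables, is far better. The value of $\mathfrak c$ proposed in \cite{PSTV} is known to be incorrect in general \cite{Shu2,Str}. We do not compare our constant with the revised prediction in \cite{CLTT}.

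As in the work of Browning and Heath-Brown \cite{BHB} on rational points, the assumption that $X$ is a complete intersection can be dropped.

\begin{corollary}\label{cor:degree}
Given $\Delta,m\in\N$ there is $n_0$ such that the following holds. Let $X$ be a smooth, geometrically irreducible subvariety of a projective space over $\Q$, and let $D$ be as in \eqref{eq:D} with $\mu_\nu\leq m$. If $\deg X\leq\Delta$, $\sum_\nu\deg D_\nu\leq\Delta$ and $\dim X\geq n_0$, then $-(K_X+D)$ is the class of $\cc O(a)$ for some $a>0$ and the conclusions of Theorem~\ref{thm:main} hold.
\end{corollary}

\subsection{Zeros in powerful numbers and in perfect powers}
The analytic part of the proof does not need smoothness. For forms $\bb f=(f_1,\ldots,f_R)$ let $h(\bb f)$ be the least $r$ with the following property: for some $\delta$, a non-trivial rational linear combination of the $f_j$ of degree $\delta$ lies in an ideal of $\Q[\bb x]$ generated by $r$ forms, each of which is a variable or has degree between $1$ and $\delta-1$. If no $f_j$ is linear this is the $h$-invariant of Schmidt \cite{Schm}. We always have $h(\bb f)\leq n$, and we put $h(\bb f)=n$ if $R=0$. For a smooth complete intersection defined by forms of degree at least $2$ one has $h(\bb f)\geq(n-R)/2$; see \S\ref{s:prep}.

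\begin{theorem}\label{thm:powers}
Let $f_1,\ldots,f_R\in\Z[x_1,\ldots,x_n]$ be forms of degrees $d_j\in[2,d]$, let $1\leq m_i\leq m$ be integers, and assume that $h(\bb f)\geq((R+2)m)^{C_d}$. Put
\[
a=\sum_{i=1}^n\frac1{m_i}-\sum_{j=1}^Rd_j,\qquad\vartheta=\frac1{8m(m+1)(R+2)} .
\]
\begin{enumerate}
\item[(i)] The number of primitive $\bb x\in\Z^n$ with $\bb f(\bb x)=\bb0$, such that $0<|x_i|\leq B$ and $x_i$ is $m_i$-full for all $i$, is $\mathfrak cB^a+O(B^{a-\vartheta})$. Here $\mathfrak c$ is the sum of products of local densities in \eqref{eq:asymp}.
\item[(ii)] The number of primitive $\bb u\in\N^n$ with $u_i^{m_i}\leq B$ and $\bb f(u_1^{m_1},\ldots,u_n^{m_n})=\bb0$ is $\mathfrak S\mathfrak JB^a+O(B^{a-\vartheta})$. One has $\mathfrak S\mathfrak J>0$ if this system has a non-singular solution in $(0,1)^n$ and a non-singular primitive solution in $\Z_p^n$ for every prime $p$.
\end{enumerate}
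\end{theorem}

The form $f(u_1^m,\ldots,u_n^m)$ has degree $md$. Treated as a general form, it would require a number of variables exponential in $m$, whether one uses \cite{Bir} or the recent improvement \cite{DW}.

\subsection{Weyl's inequality for forms in powers}
As in \cite{VV,BY} we write $x_i=c_iu_i^{m_i}$ and sum over the cofactors $c_i$. We therefore need estimates that are uniform in a separate multiplier for each coordinate, in a range that does not shrink as $n$ grows. Schindler and Sofos \cite{SS} obtained uniformity of this kind, for linear substitutions, by Weyl differencing in lopsided boxes. Differencing in $\bb u$ would cost a factor $2^{md}$ here.

Instead we sort monomials by the number $k\leq d$ of distinct variables that they contain, and start with the largest $k$. Their coefficients form a tensor of order $k$. If this tensor has large rank on $k$ disjoint sets of indices, then H\"older's inequality and Vinogradov's mean value theorem lead to a multilinear exponential sum, at a cost polynomial in $m$. If not, these monomials can be expressed through a few forms with smaller $k$, and we continue.

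The link between rank and disjoint sets of indices is due to Karam \cite{Kar}, and Gowers and Karam \cite{GK} used it for polynomials on product sets over finite fields. We prove the polynomial version that we need in \S\ref{s:tensors}, by the device of differentiating an equation found in \cite{BDE,DK}. Fixing the values of the factors of a form of low rank is a technique of Cook and Magyar \cite{CMa}. The exponential sum estimate occupies \S\ref{s:weyl}, the circle method is carried out in \S\ref{s:circle}, and the results above are deduced in \S\ref{s:proofs}.

\begin{notation}
We write $[n]=\{1,\ldots,n\}$ and $e(z)=e^{2\pi iz}$. The supremum norm of a vector is $|\bb x|$, its distance from the integer lattice is $\|\bb x\|$, and $\bb e_i$ is the $i$-th unit vector. Averages are denoted by $\E$. For a rational vector space or ideal $\cc V$ we put $\cc V_\R=\cc V\otimes\R$. The part of degree $\delta$ of a polynomial $P$ is $P_\delta$. The letter $C$ denotes constants that depend only on $d$. Implied constants, and the meaning of ``large $B$'', may depend on all the fixed data, including $n$ and all rational polynomials and exponents that have been fixed. They never depend on $B$, on the cofactors $c_i$, on the cell or on real coefficients.
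\end{notation}

\section{Tensors and forms of low rank}\label{s:tensors}

A \emph{pattern} is a tuple of integers $\lambda=(\lambda_1,\ldots,\lambda_k)$ with $\lambda_1\geq\cdots\geq\lambda_k\geq1$ and $|\lambda|:=\sum_j\lambda_j\leq d$. We call $k$ its \emph{level}. A monomial has pattern $\lambda$ if it equals $x_{i_1}^{\lambda_1}\cdots x_{i_k}^{\lambda_k}$ with distinct $i_1,\ldots,i_k$. The level of a polynomial is the largest level of its monomials. There are fewer than $2^d$ patterns. We fix a total order $\prec$ on them that compares levels first and then degrees, ties being broken arbitrarily.

Let $\cc P_\lambda$ be the rational span of the monomials of pattern $\lambda$, and let $P_\lambda$ be the component of a polynomial $P$ in $(\cc P_\lambda)_\R$. For $G\in(\cc P_\lambda)_\R$ we define $T_G(i_1,\ldots,i_k)$ to be the coefficient of $\prod_jx_{i_j}^{\lambda_j}$ in $G$ if the indices are distinct, and $0$ otherwise. Tensors are identified with multilinear forms.

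For $k\geq2$, the partition rank $\PR(T)$ is the least number of terms needed to write $T$ as a sum of products of two complex multilinear forms in complementary non-empty sets of its $k$ arguments. It is subadditive and does not increase under linear substitutions in the arguments. It drops by at most one when an index is deleted from one of the $k$ index sets. We need the following inequality of Cohen and Moshkovitz \cite[Cor.~3]{CMo}, which with a larger constant goes back to Schmidt \cite{Schm}:
\begin{equation}\label{eq:CM}
\PR(T)\leq(2^{k-1}-1)\operatorname{codim}_\C\{(\bb y_1,\ldots,\bb y_{k-1}):T(\bb y_1,\ldots,\bb y_{k-1},\cdot)=0\}.
\end{equation}

A \emph{system of blocks} is a tuple $\bb I=(I_1,\ldots,I_k)$ of pairwise disjoint sets of indices. We put $|\bb I|=\sum_j|I_j|$ and write $T|\bb I$ for the restriction of $T$ to $I_1\times\cdots\times I_k$.

\begin{lemma}\label{lem:core}
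Let $k\geq2$, $\rho\in\N$ and $N=2\rho+1$. Let $\cc Z$ be a finite set and $T:\cc Z^k\to\Q$. Then one of the following holds.
\begin{enumerate}
\item[(i)] There is a system of blocks $\bb I$ in $\cc Z$ with $|\bb I|\leq kN^k$ and $\PR(T|\bb I)>\rho$.
\item[(ii)] There is a set $J\subset\cc Z$ with $|J|\leq kN^k$, and there are at most $(N+1)^k$ rational tensors, each a function of $(i_j)_{j\in A}$ for a non-empty proper subset $A\subset[k]$, with the following property. On $k$-tuples of distinct elements of $\cc Z\setminus J$, the tensor $T$ is a rational linear combination of products of these tensors whose sets $A$ partition $[k]$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a system of blocks $\bb I$, consider families $\bb v$ of vectors $\bb v_{j,b}\in\R^{I_j}$, with $j\in[k]$ and $b\in[N]$, and define
\[
\Psi_{\bb I}(\bb v)=\big(T(\bb v_{1,b_1},\ldots,\bb v_{k,b_k})\big)_{\bb b\in[N]^k}\in\R^{N^k}.
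\]
Let $\nu$ be the largest rank attained by the differential of any of these maps at any point. Choose a $\nu\times\nu$ minor of a Jacobian matrix that is not identically zero. It is a polynomial of degree at most $(k-1)\nu$ in the entries of $\bb v$. Pick one of its monomials, and delete from the blocks every index that is needed neither for this monomial nor for the $\nu$ columns. This leaves a system $\bb I$ with $|\bb I|\leq kN^k$ for which the minor is still a non-zero polynomial. Hence the differential of $\Psi_{\bb I}$ has rank $\nu$ at some rational point $\bb v$.

Suppose that $\nu=N^k$. Then the image of $\Psi_{\bb I}$ contains an open subset of $\R^{N^k}$. The tensors in $\C^{N^k}$ of partition rank at most $\rho$ are covered by finitely many polynomial images of spaces of dimension at most $2\rho N^{k-1}<N^k$, so they lie in a proper subvariety. Some value of $\Psi_{\bb I}$ therefore has partition rank greater than $\rho$. It comes from $T|\bb I$ by linear substitutions, and (i) follows.

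Now suppose that $\nu<N^k$, and put $J=\bigcup_jI_j$. By the maximality of $\nu$, the map $\Psi_{\bb I}$ has constant rank near $\bb v$. So there is a smooth function $\Phi$ near $\Psi_{\bb I}(\bb v)$ such that $\Phi\circ\Psi_{\bb I}=0$ near $\bb v$, and such that the partial derivative of $\Phi$ in some coordinate $\bb b^*$ is non-zero at $\Psi_{\bb I}(\bb v)$.

Let $i_1,\ldots,i_k\notin J$ be distinct and put $\bb I'=(I_j\cup\{i_j\})_j$. The map $\Psi_{\bb I'}$ also has constant rank $\nu$ near $\bb v$, so locally it is a submersion followed by an embedding. Restricted to the domain of $\Psi_{\bb I}$, this submersion remains a submersion at $\bb v$. Thus every value of $\Psi_{\bb I'}$ at a point near $\bb v$ is a value of $\Psi_{\bb I}$ at a point near $\bb v$, and $\Phi\circ\Psi_{\bb I'}=0$ near $\bb v$.

In this identity replace $\bb v_{j,b_j^*}$ by $\bb v_{j,b_j^*}+s_j\bb e_{i_j}$ for each $j$, and apply $\partial^k/\partial s_1\cdots\partial s_k$ at $\bb s=\bb0$. The chain rule gives a sum over the partitions of $[k]$. The partition with one part contributes a fixed non-zero multiple of $T(i_1,\ldots,i_k)$. Any other partition contributes a real linear combination, with coefficients independent of the $i_j$, of products over its parts $A$ of the quantities obtained from $T$ by inserting $\bb e_{i_j}$ for $j\in A$ and some $\bb v_{j,b_j}$ for $j\notin A$. These are rational tensors, and their number is at most $\sum_AN^{k-|A|}=(N+1)^k$. Since $T$ is rational as well, the coefficients can be taken to be rational. This proves (ii).
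\end{proof}

\begin{definition}
Let $\lambda$ have level $k\geq2$. A form $G\in\cc P_\lambda$ is \emph{$r$-reducible} if $G=\Gamma(\bb g)+G'$, where
\begin{itemize}
\item $\bb g$ is a tuple of at most $r$ integer forms, each of level less than $k$ and of degree between $1$ and $|\lambda|-1$;
\item $\Gamma$ is a rational polynomial without constant term;
\item $G'$ is a rational form of degree $|\lambda|$ and level less than $k$.
\end{itemize}
For a subspace $\cc V\subset\cc P_\lambda$ we let $\cc V^{(r)}$ be the span of its $r$-reducible elements.
\end{definition}

\begin{lemma}\label{lem:blocks}
Let $\lambda$ have level $k\geq2$, let $\cc V\subset\cc P_\lambda$ have dimension at most $M$, and let $\rho,z\in\N$. Put
\[
N=2M\rho+1,\qquad W=MkN^k,\qquad r=d(z+W)+(N+1)^k .
\]
For every $J_0\subset[n]$ with $|J_0|\leq z$ there is a system of blocks $\bb I$ avoiding $J_0$, with $|\bb I|\leq W$, such that every $G\in\cc V$ with $\PR(T_G|\bb I)\leq\rho$ lies in $\cc V^{(r)}$.
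\end{lemma}

\begin{proof}
Let $\cc V(\bb I)$ be the span of those $G\in\cc V$ with $\PR(T_G|\bb I)\leq\rho$. Its elements have partition rank at most $M\rho$ on $\bb I$, and it can only shrink when the blocks are enlarged. We start with empty blocks and add at most $kN^k$ indices at each step, in such a way that $\dim\cc V(\bb I)$ decreases. There are thus at most $M$ steps.

Suppose that some $G\notin\cc V^{(r)}$ has $\PR(T_G|\bb I)\leq\rho$. Apply Lemma~\ref{lem:core}, with $M\rho$ in place of $\rho$, to $T_G$ on the set $\cc Z$ of indices outside $J_0$ and the current blocks. In case (i) we adjoin the new blocks to the old ones. Then $G$ no longer lies in $\cc V(\bb I)$, as required.

It remains to show that in case (ii) the form $G$ would be $r$-reducible. There are at most $z+W$ indices outside $\cc Z\setminus J$. The terms of $G$ that involve such an index $i$ can be collected as $\sum_i\sum_{l<d}x_i^lg_{i,l}$, with forms $g_{i,l}$ of level at most $k-1$ and degree $|\lambda|-l\geq1$. Counting the $x_i$ as well, this uses at most $d(z+W)$ forms. The rest of $G$ is a constant multiple of
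\[
\sum T_G(i_1,\ldots,i_k)\prod_jx_{i_j}^{\lambda_j},
\]
summed over distinct indices in $\cc Z\setminus J$. To each tensor $T_A$ in (ii) attach the form $g_A=\sum T_A((i_j)_{j\in A})\prod_{j\in A}x_{i_j}^{\lambda_j}$, with the indices running over $\cc Z\setminus J$. The displayed sum is then a linear combination of products of the $g_A$, apart from terms in which two indices coincide. Those terms have level less than $k$. Clearing denominators completes the proof.
\end{proof}

\section{A version of Weyl's inequality for forms in powers}\label{s:weyl}

Throughout this section we fix integers $m_1,\ldots,m_n\in[1,m]$, and $B$ is a large parameter.

\begin{definition}
A \emph{$(Q,K)$-cell} $\cc C$ consists of non-zero integers $c_1,\ldots,c_n$ with $\prod_i|c_i|\leq B^K$, a positive integer $q\leq Q$, and non-empty progressions of integers
\[
\cc U_i=\{v_i+qh:1\leq h\leq H_i\}\subset[1,U_i],\qquad U_i:=(B/|c_i|)^{1/m_i},\qquad H_i\geq U_i/Q .
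\]
For a real polynomial $P$ we put
\[
\Lambda(\cc C,P)=\max_{\boldsymbol\xi\in\R^n}\Big|\E_{\bb u\in\prod_i\cc U_i}\,e\big(P(\bb x)+\boldsymbol\xi\cdot\bb u\big)\Big|,\qquad\text{where }x_i=c_iu_i^{m_i}.
\]
A real form of degree $\delta$ is \emph{$Y$-major} if it equals $P'/q'+P''$, where $1\leq q'\leq Y$ is an integer, $P'$ is an integer form of degree $\delta$, and the coefficients of $P''$ are at most $YB^{-\delta}$ in absolute value.
\end{definition}

For $Y,Y'\geq2$, the sum of a $Y$-major and a $Y'$-major form of the same degree is $YY'$-major. Our goal is the following inverse theorem. It is essential that $\kappa$ is independent of $K$, $M$ and $n$.

\begin{theorem}\label{thm:inverse}
There is $C=C(d)$ such that the following holds with $\kappa=(2m)^C$. Let $K,M\geq1$ and $0<\theta\leq1/\kappa$. Let $\cc V$ be a space of rational polynomials of degree at most $d$, with $\dim\cc V\leq M$. If $d=1$, assume that these involve only variables $x_i$ with $m_i\geq2$. Then there is a finite collection of ideals of $\Q[\bb x]$ with two properties.
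\begin{enumerate}
\item[(i)] Each ideal is generated by at most $(2KMm/\theta)^C$ forms, which are variables or have degree between $1$ and $d-1$.
\item[(ii)] If $B$ is large, $P\in\cc V_\R$ and $\Lambda(\cc C,P)\geq B^{-K}$ for some $(B^\theta,K)$-cell $\cc C$, then $P_d$ is congruent to a $B^{\kappa\theta}$-major form modulo $\mathfrak a_\R$, for some ideal $\mathfrak a$ in the collection.
\end{enumerate}
\end{theorem}

\subsection{Preparations}
The first two lemmas remove terms from the phase.

\begin{lemma}\label{lem:remove}
Let $Y\geq2$, let $P^\sharp$ be a $Y$-major form of degree at most $d$, and let $P$ be a real polynomial. For every $(Q,K)$-cell $\cc C$ there is an $(8QY^2,K)$-cell $\cc C'$ with $\Lambda(\cc C',P)\gg\Lambda(\cc C,P+P^\sharp)$.
\end{lemma}

\begin{proof}
Write $P^\sharp=P'/q'+P''$ as in the definition. Split each $\cc U_i$ into residue classes modulo $qq'$. Cut each class into $\lceil Y\rceil$ consecutive pieces whose sizes differ by at most one, and discard the empty pieces. Each piece has at least $H_i/(8Y^2)$ elements and diameter at most $U_i/Y$. This partitions $\cc C$ into $(8QY^2,K)$-cells, on one of which the average defining $\Lambda(\cc C,P+P^\sharp)$ is at least as large in modulus. On that cell $P'(\bb x)/q'$ is constant modulo $1$.

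We have $x_i=\pm B(u_i/U_i)^{m_i}$, so $P''(\bb x)/Y$ is a polynomial in the $u_i/U_i$ with bounded coefficients. On our cell $u_i/U_i=\beta_i+\tau_i/Y$, with $\beta_i\in[0,1]$ fixed and $\tau_i\in[0,1]$. Hence $P''(\bb x)$ is a constant plus a polynomial in $\boldsymbol\tau$ with bounded coefficients. After multiplication by a smooth cut-off, $e(P''(\bb x))$ has a Fourier expansion in $\boldsymbol\tau$ whose coefficients have $\ell^1$-norm $O(1)$. Each term of it is a linear phase in $\bb u$, and the lemma follows.
\end{proof}

\begin{lemma}\label{lem:fix}
Let $g_1,\ldots,g_r$ be fixed integer polynomials of degree at most $d$, and let $P$ and $\Gamma$ be real polynomials. For every cell $\cc C$ there is $\boldsymbol\varphi\in\R^r$ with
$\Lambda(\cc C,P+\boldsymbol\varphi\cdot\bb g)\gg B^{-dr}\Lambda(\cc C,P+\Gamma(\bb g))$.
\end{lemma}

\begin{proof}
On a cell we have $|\bb x|\leq B$. Hence
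\[
e(\Gamma(\bb g(\bb x)))=\sum_{\bb y\in\Z^r,\ |\bb y|\ll B^d}e(\Gamma(\bb y))\int_{[0,1]^r}e\big(\boldsymbol\varphi\cdot(\bb g(\bb x)-\bb y)\big)\,d\boldsymbol\varphi ,
\]
and it suffices to apply the triangle inequality.
\end{proof}

The next lemma replaces Davenport's shrinking lemma.

\begin{lemma}\label{lem:mono}
Let $\cc B=\{\bb z\in\Z^l:|z_i|\leq b_i\}$ with $b_i\in\N$. Let $\Phi:\Z^l\to\R_{\geq0}$ be an average of characters of $\Z^l$. Let $\bb z$ be a random element of $\cc B$ that takes each value with probability at most $A/|\cc B|$. If $\bb w,\bb w'$ are independent, identically distributed random elements of $\cc B$, then
$\E\,\Phi(\bb z)\ll_lA\,\E\,\Phi(\bb w-\bb w')$.
\end{lemma}

\begin{proof}
Let $\bb y,\bb y'$ be independent and uniform on the box with sides $2b_i$ in place of $b_i$. Then $\bb y-\bb y'$ takes each value in the box with sides $3b_i$ with probability $\gg_l1/|\cc B|$. So $\bb y-\bb y'+\bb w-\bb w'$ takes each value in $\cc B$ with probability $\gg_l1/|\cc B|$. Since $\Phi\geq0$, this gives
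\[
\E\,\Phi(\bb z)\ll_lA\,\E\,\Phi(\bb y-\bb y'+\bb w-\bb w').
\]
For each character $\chi$ we have $\E\chi(\bb y-\bb y'+\bb w-\bb w')=|\E\chi(\bb y)|^2|\E\chi(\bb w)|^2\leq\E\chi(\bb w-\bb w')$. Averaging over $\chi$ finishes the proof.
\end{proof}

We also need two deep estimates. The first is Vinogradov's mean value theorem \cite{BDG,Woo}. It says that for $s=l(l+1)/2$ and $\epsilon>0$,
\begin{equation}\label{eq:VMVT}
\#\Big\{\bb h\in[H]^{2s}:\sum_{\nu=1}^{2s}(-1)^\nu h_\nu^j=0\ \ (1\leq j\leq l)\Big\}\ll_{l,\epsilon}H^{s+\epsilon}.
\end{equation}
The second is its consequence \cite[Thm.~5]{Bou}, which for $l=2$ is Weyl's inequality. If $\phi(h)=\gamma h^l+\cdots$ is a real polynomial, $l\geq2$, and $|\gamma-b/q|\leq q^{-2}$ with $\gcd(b,q)=1$, then
\begin{equation}\label{eq:Weyl}
\E_{h\in[H]}e(\phi(h))\ll_{l,\epsilon}H^\epsilon\big(q^{-1}+H^{-1}+qH^{-l}\big)^{1/(l(l-1))}.
\end{equation}

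\subsection{Polynomials of level one}

\begin{lemma}\label{lem:one}
Let $\cc V\subset\cc P_{(d)}$ have dimension at most $M$. If $d=1$, assume that it involves only variables with $m_i\geq2$. Let $K\geq1$, $0<\theta\leq1/(3m)$ and $Q=B^\theta$, with $B$ large. Suppose that $P$ has level at most $1$ and degree at most $d$, that $P_d\in\cc V_\R$, and that $\Lambda(\cc C,P)\geq B^{-K}$ for a $(Q,K)$-cell $\cc C$. Then $P_d$ becomes $Q^{md+2}$-major after at most $(2KMm/\theta)^C$ of its terms are deleted.
\end{lemma}

\begin{proof}
Write $P_d=\sum_i\gamma_ix_i^d$. Put $\tau=\theta/((d+1)M)$ and $Y=B^\tau$. The average defining $\Lambda(\cc C,P)$ is a product of $n$ averages in one variable. Let $J$ be the set of $i$ for which $|c_i|>Y$, or for which the $i$-th factor has modulus less than $Y^{-1/(md)^2}$. Then $|J|\leq K(1+(md)^2)/\tau$.

Let $i\notin J$ and $l=m_id$. If $l=1$ then $\gamma_i=0$, so assume that $l\geq2$. In the $i$-th factor the coefficient of $h^l$ is $\gamma_iL_i^d$, where $L_i=c_iq^{m_i}$. Also $H_i\geq(B/Y)^{1/m}/Q\geq Y$. Dirichlet's theorem gives a reduced fraction with denominator $q_i\leq H_i^l/Y$ such that $\|q_i\gamma_iL_i^d\|\leq Y/H_i^l$. If $q_i>Y$, then \eqref{eq:Weyl} contradicts $i\notin J$ for large $B$. Hence $q_i\leq Y$. Since $|L_i|H_i^{m_i}\geq B/Q^m$, the number $\gamma_i$ is within $YQ^{md}B^{-d}$ of a fraction with denominator $q_i|c_i|^dq^{md}$, and $q_i|c_i|^d\leq Y^{d+1}$.

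The vector $(\gamma_i)_{i\notin J}$ lies in a rational subspace of dimension at most $M$ that depends only on $J$. So all its entries are fixed rational linear combinations of at most $M$ of them. We obtain a common denominator of size $O(Y^{(d+1)M}Q^{md})=O(Q^{md+1})$, with errors $O(Q^{md+1}B^{-d})$.
\end{proof}

\subsection{The leading pattern}
The next lemma is the heart of the paper.

\begin{lemma}\label{lem:top}
Let $\lambda$ have level $k\geq2$ and let $\cc V\subset\cc P_\lambda$ have dimension at most $M$. Let $K\geq1$, $0<\theta\leq1/(2m+5)$ and $Q=B^\theta$. There is $r\leq(2KMm/\theta)^C$, independent of $B$, such that the following holds for large $B$. Suppose that all non-constant monomials of the real polynomial $P$ have pattern $\preceq\lambda$, that $P_\lambda\in\cc V_\R$, and that $\Lambda(\cc C,P)\geq B^{-K}$ for a $(Q,K)$-cell $\cc C$. Then $P_\lambda$ is the sum of an element of $\cc V^{(r)}_\R$ and a $Q^{3md}$-major form.
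\end{lemma}

\begin{proof}
Put
\[
s=\frac{md(md+1)}2,\quad K_1=K(2s)^k+1,\quad\tau=\frac\theta{2dM},\quad Y=B^\tau,\quad\rho=2^k\lceil K_1/\tau+1\rceil .
\]
Let $W$ and $r$ be as in Lemma~\ref{lem:blocks}, with $z=\lceil KW/\theta\rceil$. Note that $W$ does not depend on $z$, and that $r$ obeys the stated bound. The set $J_0=\{i:|c_i|>Q^{1/W}\}$ has at most $z$ elements, and we let $\bb I$ be the system of blocks that the lemma provides. The product of the $|c_i|$ over all indices in the blocks is then at most $Q$.

Choose a basis $G_1,\ldots,G_{M_1}$ of $\cc V$ consisting of integer forms, such that $G_1,\ldots,G_{M_0}$ span $\cc V^{(r)}$. Write $P_\lambda=\sum_\nu\beta_\nu G_\nu$ and $T=T_{P_\lambda}$. We may assume that $M_0<M_1$, so that the blocks are non-empty. We must find good rational approximations to the $\beta_\nu$ with $\nu>M_0$.

\emph{Step 1: passing to a multilinear sum.}
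Write $u_i=v_i+qh_i$. Fix the $h_i$ outside the blocks in such a way that the average over the rest has modulus at least $B^{-K}$. Let $\phi(\bb h_1,\ldots,\bb h_k)$ be the resulting phase, where $\bb h_j=(h_i)_{i\in I_j}$. Applying H\"older's inequality with exponent $2s$ once for each block, we find that
\[
B^{-K(2s)^k}\leq\E\,e\Big(\sum_{\nu_1,\ldots,\nu_k\in[2s]}(-1)^{\nu_1+\cdots+\nu_k}\phi\big(\bb h_1^{(\nu_1)},\ldots,\bb h_k^{(\nu_k)}\big)\Big),
\]
where the $\bb h_j^{(\nu)}$ are independent copies of $\bb h_j$.

Every monomial of $\phi$ that misses a block cancels in the alternating sum. As $P$ has level at most $k$, each remaining monomial has exactly one variable in each block, and its coefficient does not involve the fixed variables. The new phase is therefore a $k$-linear form $\cc A(\bb z_1,\ldots,\bb z_k)$ in the independent random vectors
\[
\bb z_j=(z_{i,l})_{i\in I_j,\ l\in[md]},\qquad z_{i,l}=\sum_{\nu=1}^{2s}(-1)^\nu\big(h_i^{(\nu)}\big)^l .
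\]
Let $L_i=c_iq^{m_i}$. For $i_j\in I_j$, the coefficient of $\prod_jz_{i_j,\,m_{i_j}\lambda_j}$ in $\cc A$ is
\begin{equation}\label{eq:coeff}
T(i_1,\ldots,i_k)\prod_{j=1}^kL_{i_j}^{\lambda_j}.
\end{equation}
Indeed, a monomial $\prod_jx_{i_j}^{\lambda_j'}$ can contribute only if $\lambda'_j\geq\lambda_j$ for all $j$. This forces $\lambda'=\lambda$, because the monomials of level $k$ in $P$ have degree at most $|\lambda|$.

\emph{Step 2: shrinking.}
The vector $\bb z_j$ lies in the box $\cc B_j$ given by $|z_{i,l}|\leq sH_i^l$. It is the difference of two independent copies of a random vector, so its most likely value is $\bb0$. By \eqref{eq:VMVT} it takes each value with probability $\ll B^\epsilon/|\cc B_j|$. Put
\[
L=q^m\prod_{j=1}^k\prod_{i\in I_j}|c_i|\leq Q^{m+1},\qquad Z=\frac B{Q^mL}\geq Q^4 .
\]
For $i$ in a block we have $L_i\mid L$ and $ZL/|L_i|\leq H_i^{m_i}$.

For $j<k$ let $t_j\leq Z^{\lambda_j}/Y$ be any power of $2$, and let $\bb y_j$ be uniform on the integer points of $[1,Y]^{I_j}$. Let $t_k=1$, and let $\bb y_k$ be uniform on the integer points of $[1,Z^{\lambda_k}]^{I_k}$. Define $\bb w_j\in\cc B_j$ to have the entry $(L/L_i)^{\lambda_j}t_jy_{j,i}$ in position $(i,m_i\lambda_j)$ for each $i\in I_j$, and zeros elsewhere.

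We now replace $\bb z_j$ by $\bb w_j-\bb w_j'$, for $j=1,\ldots,k$ in turn, using Lemma~\ref{lem:mono}. The function $\Phi$ is the average of $e(\cc A)$ over the other $k-1$ arguments. It is an average of characters. It is non-negative because $k\geq2$ and each of the other arguments is a difference of two independent copies of a random vector. With $t=t_1\cdots t_{k-1}$ and $\epsilon$ small, \eqref{eq:coeff} now yields
\begin{equation}\label{eq:multi}
\E\,e\big(tL^{|\lambda|}T(\bb y_1-\bb y_1',\ldots,\bb y_k-\bb y_k')\big)\gg B^{-K_1+1/2}.
\end{equation}
Here $t$ may be any power of $2$ up to some power of two $t^*\geq Z^{|\lambda|-\lambda_k}/(2Y)^{k-1}$.

\emph{Step 3: a rational approximation for each $t$.}
Put $\bb y=(\bb y_j-\bb y_j')_{j<k}$ and $n_1=\sum_{j<k}|I_j|$. If the inequality
\begin{equation}\label{eq:small}
\big\|tL^{|\lambda|}T(\bb y,\bb e_l)\big\|\leq YZ^{-\lambda_k}
\end{equation}
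fails for more than $K_1/\tau$ indices $l\in I_k$, then the average over $\bb y_k,\bb y_k'$ in \eqref{eq:multi} is $O(B^{-2K_1})$. Such $\bb y$ are therefore negligible. Each value of $\bb y$ has probability $O(Y^{-n_1})$. By the pigeonhole principle there is a set $I_k'\subset I_k$ with $|I_k\setminus I_k'|\leq K_1/\tau$, and a set $\cc G$ of $\gg Y^{n_1-K_1/\tau}$ integer points with $|\bb y|\leq Y$, such that \eqref{eq:small} holds for all $\bb y\in\cc G$ and $l\in I_k'$.

We next follow Dietmann \cite{Die} and Schindler \cite{Sch} and consider the span of the integer vectors
\[
\bb p(\bb y,l)=\big(T_{G_\nu}(\bb y,\bb e_l)\big)_{\nu\leq M_1}\qquad(\bb y\in\cc G,\ l\in I_k').
\]
Suppose that $\bb b\in\Q^{M_1}$ is orthogonal to all of them, and put $G=\sum_\nu b_\nu G_\nu$. The variety defined by $T_G(\bb y,\bb e_l)=0$ for $l\in I_k'$ contains $\cc G$. An affine variety of dimension $\delta$ has $O(Y^\delta)$ integer points with $|\bb y|\leq Y$, where the constant depends only on its degree and on the ambient dimension \cite[Thm.~3.1]{Bro}. For large $B$ our variety thus has codimension at most $K_1/\tau+1$. By \eqref{eq:CM},
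\[
\PR(T_G|\bb I)\leq(2^{k-1}-1)(K_1/\tau+1)+K_1/\tau\leq\rho .
\]
Hence $G\in\cc V^{(r)}$, which means that $b_\nu=0$ for $\nu>M_0$.

It follows that the span of the $\bb p(\bb y,l)$ contains $\bb e_\nu$ for every $\nu>M_0$. Choose a basis of the span among these vectors, which have size $O(Y^{k-1})$. By Cramer's rule there is a positive integer $\Delta_t\ll Y^{(k-1)M}$ such that each $\Delta_t\bb e_\nu$ with $\nu>M_0$ is an integer combination of the basis, with coefficients $O(Y^{(k-1)M})$. We have $T(\bb y,\bb e_l)=\boldsymbol\beta\cdot\bb p(\bb y,l)$ and $Y^{kM}\leq Q^{1/2}$. So for large $B$, the vector $\boldsymbol\omega=(L^{|\lambda|}\beta_\nu)_{\nu>M_0}$ satisfies
\begin{equation}\label{eq:eacht}
\Delta_t\leq Q,\qquad\|\Delta_tt\boldsymbol\omega\|\leq\varepsilon_0:=QZ^{-\lambda_k}.
\end{equation}

\emph{Step 4: combining the approximations.}
Taking $t=1$ gives $\boldsymbol\omega=\bb b/\Delta_1+\boldsymbol\zeta$ with $\bb b$ integral and $|\boldsymbol\zeta|\leq\varepsilon_0$. Suppose that $t^*|\boldsymbol\zeta|>\varepsilon_0$, and let $t$ be the least power of $2$ with $t|\boldsymbol\zeta|>\varepsilon_0$. Then $t\leq t^*$ and $t|\boldsymbol\zeta|\leq2\varepsilon_0$. By \eqref{eq:eacht}, $t\boldsymbol\omega$ is within $\varepsilon_0$ of some $\bb b'/\Delta_t$, so
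\[
|t\bb b/\Delta_1-\bb b'/\Delta_t|\leq3\varepsilon_0<Q^{-2}.
\]
The two rational vectors must coincide. But then $t|\boldsymbol\zeta|\leq\varepsilon_0$, a contradiction. We conclude that $|\boldsymbol\zeta|\leq\varepsilon_0/t^*\leq Q^2Z^{-|\lambda|}$.

Since $ZL=B/Q^m$, the $\beta_\nu$ with $\nu>M_0$ are within $Q^{md+2}B^{-|\lambda|}$ of fractions with the common denominator $\Delta_1L^{|\lambda|}\leq Q^{(m+1)d+1}$. As $md\geq2$, the form $\sum_{\nu>M_0}\beta_\nu G_\nu$ is $Q^{3md}$-major for large $B$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:inverse}}
Constant terms play no part. At the cost of multiplying $M$ by $2^d$, we may assume that $\cc V=\bigoplus_{\lambda'\preceq\lambda}\cc V_{\lambda'}$ with $\cc V_{\lambda'}\subset\cc P_{\lambda'}$. We use induction on $\lambda$, and allow $C$ to grow at each of the fewer than $2^d$ steps. If $\lambda$ has level $1$, the result follows from Lemma~\ref{lem:one}, with ideals generated by variables.

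Let $\lambda$ have level $k\geq2$, and let $\kappa'$ be the value of $\kappa$ for the preceding pattern. Put $Q=B^\theta$. Take $r$ from Lemma~\ref{lem:top}, applied to $\cc V_\lambda$. Fix a basis of $\cc V_\lambda^{(r)}$ consisting of $r$-reducible forms $G_\nu=\Gamma_\nu(\bb g)+G_\nu'$, where $\bb g$ lists all the auxiliary forms, at most $Mr$ in number. Lemma~\ref{lem:top} gives
\[
P=(P-P_\lambda)+\sum_\nu\beta_\nu G_\nu'+\sum_\nu\beta_\nu\Gamma_\nu(\bb g)+P^\sharp,
\]
where $P^\sharp$ is a $Q^{3md}$-major form of degree $|\lambda|$. Apply Lemma~\ref{lem:remove} to $P^\sharp$, and then Lemma~\ref{lem:fix}. With $K'=K+dMr+1$ we obtain a $(Q^{7md},K')$-cell $\cc C'$ and a polynomial
\[
P'=(P-P_\lambda)+\sum_\nu\beta_\nu G'_\nu+\boldsymbol\varphi\cdot\bb g
\]
such that $\Lambda(\cc C',P')\geq B^{-K'}$.

Let $\cc V'$ be spanned by the $\cc V_{\lambda'}$ with $\lambda'\prec\lambda$ and by the pattern components of the $G_\nu'$ and of $\bb g$. This space is independent of $B$, $P$ and $\cc C$. It involves only patterns $\prec\lambda$, it has dimension at most $M+2^d(M+Mr)$, and $P'\in\cc V'_\R$. The induction hypothesis, with $7md\theta$ in place of $\theta$, shows that $P'_d$ is congruent to a $Q^{7md\kappa'}$-major form modulo $\mathfrak a'_\R$, where $\mathfrak a'$ comes from a finite collection.

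The forms $\bb g$ have degree less than $|\lambda|\leq d$. So $P_d=P'_d$ if $|\lambda|<d$, while $P_d\equiv P_d'+P^\sharp$ modulo $(\bb g)_\R$ if $|\lambda|=d$. The theorem follows with the ideals $\mathfrak a'+(\bb g)$ and any $\kappa\geq(7\kappa'+3)md$. The number of generators is bounded by a power of $2KMm/\theta$ depending only on $d$, because $r$, $K'$ and $\dim\cc V'$ are. \qed

\subsection{A minor arc estimate}
Given forms $f_1,\ldots,f_R$ of degrees $d_j$, let $\mathfrak M(Y)$ be the set of $\bal\in(\R/\Z)^R$ for which there are $q\leq Y$ and $\bb b\in\Z^R$ with $|\alpha_j-b_j/q|\leq YB^{-d_j}$ for all $j$.

\begin{corollary}\label{cor:minor}
Let $f_1,\ldots,f_R$ be integer forms of degree at most $d$, the linear ones involving only variables with $m_i\geq2$. Let $K\geq1$ and $0<\vartheta\leq1$, and assume that $h(\bb f)>(2KRm/\vartheta)^C$. Then there is $\theta\in[\vartheta(2m)^{-C},1]$ such that
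\[
\Lambda(\cc C,\bal\cdot\bb f)<B^{-K}
\]
for all large $B$, all $(B^\theta,K)$-cells $\cc C$ and all $\bal\notin\mathfrak M(B^\vartheta)$.
\end{corollary}

\begin{proof}
Let $\kappa$ be admissible in Theorem~\ref{thm:inverse} for all degrees up to $d$. Put $\theta_\delta=\vartheta(2\kappa+4)^{-\delta}$, $Q_\delta=B^{\theta_\delta}$ and $\theta=\theta_d$. Suppose that $\Lambda(\cc C,\bal\cdot\bb f)\geq B^{-K}$. We show, for $\delta=d,d-1,\ldots,1$, that there is a $(Q_\delta,K)$-cell $\cc C_\delta$ with
\[
\Lambda\Big(\cc C_\delta,\sum_{d_j\leq\delta}\alpha_jf_j\Big)\gg B^{-K}.
\]
For $\delta=d$ we take $\cc C_d=\cc C$.

Given $\cc C_\delta$, apply Theorem~\ref{thm:inverse} in degree $\delta$, with $K+1$ in place of $K$. It shows that $\sum_{d_j=\delta}\alpha_jf_j$ is congruent to a $Q_\delta^\kappa$-major form modulo $\mathfrak a_\R$, where $\mathfrak a$ has fewer than $h(\bb f)$ generators. The $f_j$ of degree $\delta$ are linearly independent modulo $\mathfrak a$. So there are rational linear functionals that vanish on the degree $\delta$ part of $\mathfrak a$ and are dual to these $f_j$, and they come from a finite list. Applying them, we find $q_\delta\ll Q_\delta^\kappa$ and integers $b_j$ with
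\[
\alpha_j-b_j/q_\delta\ll Q_\delta^\kappa B^{-\delta}\qquad(d_j=\delta).
\]
In particular $\sum_{d_j=\delta}\alpha_jf_j$ is $Q_\delta^{\kappa+1}$-major, and Lemma~\ref{lem:remove} supplies $\cc C_{\delta-1}$.

Finally $\prod_\delta Q_\delta^{\kappa+1}\leq B^\vartheta$. Taking $q=\prod_\delta q_\delta$ shows that $\bal\in\mathfrak M(B^\vartheta)$.
\end{proof}

\section{An asymptotic formula with cofactors}\label{s:circle}

Let $f_1,\ldots,f_R\in\Z[x_1,\ldots,x_n]$ be forms of degrees $d_j\in[1,d]$. Let $0\leq R_0\leq R$ and $n'=n+R-R_0$. Fix integers $m_1,\ldots,m_{n'}\in[1,m]$, and assume that the linear $f_j$ involve only variables with $m_i\geq2$. We introduce a new variable for the value of each of the last $R-R_0$ forms, by setting
\[
F_j=f_j\quad(j\leq R_0),\qquad F_{R_0+j}=f_{R_0+j}-x_{n+j}\quad(1\leq j\leq R-R_0).
\]
With the weights $w_i=1$ for $i\leq n$ and $w_{n+j}=d_{R_0+j}$, each $F_j$ is weighted homogeneous of degree $d_j$. Put
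\[
a_0=\sum_{i=1}^{n'}\frac{w_i}{m_i},\qquad a=a_0-\sum_{j=1}^Rd_j,\qquad\eta=\frac1{2m(m+1)},\qquad\vartheta=\frac\eta{4R+8}.
\]

Let $\cc S$ be a finite set of primes. Let $\cc K_i$ be the set of non-zero integers $c$ with $v_p(c)<m_i$ for $p\in\cc S$, and with $v_p(c)=0$ or $m_i<v_p(c)<2m_i$ for $p\notin\cc S$. The non-zero integers that are $m_i$-full outside $\cc S$ are exactly the numbers $cu^{m_i}$ with $c\in\cc K_i$ and $u\in\N$, and this representation is unique. Let $\cc K$ be any subset of $\prod_i\cc K_i$. For $\bb c\in\cc K$ put
\[
\bb x_{\bb c}(\bb u)=(c_iu_i^{m_i})_{i\leq n'},\qquad\varpi_{\bb c}=\prod_i|c_i|^{-1/m_i},\qquad\langle\bb c\rangle=\prod_i|c_i|,\qquad U_i=(B^{w_i}/|c_i|)^{1/m_i}.
\]
Then $\prod_iU_i=\varpi_{\bb c}B^{a_0}$. The Euler product shows that $\sum_{c\in\cc K_i}|c|^{-\sigma}$ converges for $\sigma>1/(m_i+1)$, whence
\begin{equation}\label{eq:conv}
\sum_{\bb c\in\cc K}\varpi_{\bb c}\langle\bb c\rangle^\eta<\infty .
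\end{equation}

Fix a residue class $\bb y$ modulo $q_0$ in $\Z^n$. Let $\Omega(\bb x)$ be the indicator function of the condition that $(x_1,\ldots,x_n)$ is primitive and congruent to $\bb y$ modulo $q_0$. Fix a box $\cc B\subset\R^{n'}$ whose first $n$ sides are subintervals of $[-1,1]$ of positive length. Its other sides are $[-A,A]$, where $A$ exceeds the maximum of all $|f_j|$ on $[-1,1]^n$. We let $\cc N_{\cc K}(B)$ count the pairs $(\bb c,\bb u)\in\cc K\times\N^{n'}$ for which $\bb x=\bb x_{\bb c}(\bb u)$ satisfies
\[
\bb F(\bb x)=\bb0,\qquad\Omega(\bb x)=1,\qquad(x_i/B^{w_i})_{i\leq n'}\in\cc B .
\]

For $\bb t\in\R_{>0}^{n'}$ write $\bb x^\infty_{\bb c}(\bb t)=(\sgn(c_i)t_i^{m_i})_i$. Define
\[
\Psi_{\bb c}(\bb b/q)=\int_{\widehat\Z^{n'}}\Omega(\bb x_{\bb c}(\bb u))\,e\big(\bb b\cdot\bb F(\bb x_{\bb c}(\bb u))/q\big)\,d\bb u,\qquad
I_{\bb c}(\bga)=\int_{\bb x^\infty_{\bb c}(\bb t)\in\cc B}e\big(\bga\cdot\bb F(\bb x_{\bb c}^\infty(\bb t))\big)\,d\bb t,
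\]
where $\widehat\Z=\prod_p\Z_p$ carries its Haar probability measure. The singular series and the singular integral are
\[
\mathfrak S_{\bb c}=\sum_{\bb b/q\in(\Q/\Z)^R}\Psi_{\bb c}(\bb b/q),\qquad\mathfrak J_{\bb c}=\int_{\R^R}I_{\bb c}(\bga)\,d\bga .
\]
If $\Psi_{\bb c}$ or $I_{\bb c}$ vanishes identically, we read $\mathfrak S_{\bb c}\mathfrak J_{\bb c}$ as $0$.

\begin{proposition}\label{prop:count}
If $h(\bb f)\geq((R+2)m)^C$ for a suitable $C=C(d)$, then
\begin{equation}\label{eq:asymp}
\cc N_{\cc K}(B)=B^a\sum_{\bb c\in\cc K}\varpi_{\bb c}\mathfrak S_{\bb c}\mathfrak J_{\bb c}+O(B^{a-\vartheta}).
\end{equation}
The series converges and its terms are non-negative. The term of $\bb c$ is positive if both of the following hold.
\begin{enumerate}
\item[(i)] The system $\bb F(\bb x_{\bb c}^\infty(\bb t))=\bb0$ has a non-singular solution $\bb t\in\R^{n'}_{>0}$ with $\bb x_{\bb c}^\infty(\bb t)$ in the interior of $\cc B$.
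\item[(ii)] For every prime $p$, the system $\bb F(\bb x_{\bb c}(\bb u))=\bb0$ has a non-singular solution $\bb u\in\Z_p^{n'}$ for which $(x_1,\ldots,x_n)$ is primitive and congruent to $\bb y$ modulo $q_0\Z_p$.
\end{enumerate}
\end{proposition}

By orthogonality, $\cc N_{\cc K}(B)=\sum_{\bb c}\int_{(\R/\Z)^R}S_{\bb c}(\bal)\,d\bal$, where
\[
S_{\bb c}(\bal)=\sum_{\bb u}\Omega(\bb x_{\bb c}(\bb u))\,e\big(\bal\cdot\bb F(\bb x_{\bb c}(\bb u))\big)
\]
and the sum is over $\bb u\in\N^{n'}$ with $\bb x_{\bb c}^\infty((u_i/U_i)_i)\in\cc B$.

We detect primitivity by $\sum_k\mu(k)\bb1_{k\mid x_1,\ldots,x_n}$. For square-free $k$, the condition $k\mid c_iu_i^{m_i}$ says that $k/\gcd(k,c_i)$ divides $u_i$. Moreover $\gcd(k,c_i)/k\leq|c_i|^\eta k^{-\eta}$. So the terms with $k>E$ contribute
\begin{equation}\label{eq:tail}
\ll\varpi_{\bb c}\langle\bb c\rangle^\eta B^{a_0}E^{1-n\eta}
\end{equation}
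to $S_{\bb c}(\bal)$, and likewise to $\varpi_{\bb c}B^{a_0}\Psi_{\bb c}I_{\bb c}$. Recall that $n\geq h(\bb f)$, so that $n\eta$ may be assumed to be large.

\begin{lemma}\label{lem:major}
If $\alpha_j=b_j/q+\gamma_jB^{-d_j}$ for all $j$, then
\[
\sum_{\bb c\in\cc K}\big|S_{\bb c}(\bal)-\varpi_{\bb c}B^{a_0}\Psi_{\bb c}(\bb b/q)I_{\bb c}(\bga)\big|\ll q(1+|\bga|)B^{a_0-\eta/2}.
\]
\end{lemma}

\begin{proof}
Take $E=B^{\eta/4}$. Since $n\eta\geq3$, the terms with $k>E$ are acceptable by \eqref{eq:tail} and \eqref{eq:conv}. For $k\leq E$ the summand is a bounded function of $\bb u$ of period $qq_0k$, multiplied by a bounded function of $t_i=u_i/U_i$. The latter has bounded support, and has total variation $O(1+|\bga|)$ in each variable.

For $i=1,\ldots,n'$ in turn, replace the sum over $u_i$ by $U_i$ times the integral over $(u_i,t_i)\in\widehat\Z\times\R_{>0}$. With $V=qk(1+|\bga|)$, the error in the $i$-th variable is
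\[
\ll\min(U_i,V)\leq U_i(V/U_i)^{m_i\eta}\leq U_iV|c_i|^\eta B^{-\eta}.
\]
Each other variable $u_{i'}$ contributes a factor $O(U_{i'})$. The total error for given $\bb c$ and $k$ is thus $O(\varpi_{\bb c}\langle\bb c\rangle^\eta VB^{a_0-\eta})$. Summing over $k\leq E$ and using \eqref{eq:conv} proves the lemma.
\end{proof}

\begin{lemma}\label{lem:minor}
If $\bal\notin\mathfrak M(B^\vartheta)$ then $\sum_{\bb c\in\cc K}|S_{\bb c}(\bal)|\ll B^{a_0-dR-1}$.
\end{lemma}

\begin{proof}
Put $K=(dR+2)/\eta$. By \eqref{eq:conv}, those $\bb c$ with $\langle\bb c\rangle>B^K$ contribute $O(B^{a_0-K\eta})$. Let $\theta$ be given by Corollary~\ref{cor:minor}, and take $E=B^{\theta/2}$. The hypothesis of that corollary holds if $C$ is large enough, and so does the inequality $\theta(n\eta-1)/2\geq dR+1$. The terms with $k>E$ are therefore acceptable by \eqref{eq:tail}.

For $\langle\bb c\rangle\leq B^K$ and $k\leq E$, fix the $u_i$ with $i>n$, and split the other $u_i$ into residue classes modulo $q_0k$. The divisibility and congruence conditions are constant on each class. For $i\leq n$ the variable $u_i$ ranges over an interval of length $\gg U_i$, so a non-empty class has $\gg U_i/k$ elements. For large $B$ we have thus split the sum into $(B^\theta,K)$-cells. By Corollary~\ref{cor:minor} these terms contribute $O(EB^{a_0-K})$ in total, which is acceptable.
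\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:count}]
Put $Y=B^\vartheta$, so that $B^{\eta/2}=Y^{2R+4}$. All fractions $\bb b/q$ below are reduced. For large $B$ the arcs that make up $\mathfrak M(Y)$ are disjoint, and their total measure is $O(Y^{2R+1}B^{-\sum_jd_j})$. Lemmas~\ref{lem:major} and~\ref{lem:minor} give
\begin{equation}\label{eq:trunc}
\cc N_{\cc K}(B)=B^a\sum_{\bb c}\varpi_{\bb c}\sum_{q\leq Y}\sum_{\bb b}\Psi_{\bb c}(\bb b/q)\int_{|\bga|\leq Y}I_{\bb c}(\bga)\,d\bga+O(B^aY^{-1}).
\end{equation}

To complete the sum and the integral we change the scale, as Birch \cite{Bir} does. Given $\bb b/q$ and $\bga$ with $Q=\max(q,|\bga|)$ large, use the same two lemmas with $B$ defined by $B^\vartheta=Q/2$. The point $\alpha_j=b_j/q+\gamma_jB^{-d_j}$ does not lie in $\mathfrak M(Q/2)$. Otherwise the centre of its arc would be within $2Q/B<Q^{-2}$ of $\bb b/q$, hence equal to it, and this would force $\max(q,|\bga|)\leq Q/2$. It follows that
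\begin{equation}\label{eq:decay}
\sum_{\bb c}\varpi_{\bb c}|\Psi_{\bb c}(\bb b/q)I_{\bb c}(\bga)|\ll Q^2B^{-\eta/2}+B^{-1}\ll Q^{-2R-2}.
\end{equation}
The pairs $(\bb b/q,\bga)$ with $\max(q,|\bga|)\leq Q$ have total measure $O(Q^{2R+1})$. So the completed expression converges absolutely, and it differs from the one in \eqref{eq:trunc} by $O(B^aY^{-1})$. This proves \eqref{eq:asymp}.

If $\Psi_{\bb c}(\bb0)I_{\bb c}(\bb0)=0$ then one of the two functions vanishes identically. Otherwise \eqref{eq:decay}, with $\bga=\bb0$ or with $q=1$, shows that $\mathfrak S_{\bb c}$ and $\mathfrak J_{\bb c}$ both converge absolutely. As usual, $\mathfrak S_{\bb c}$ is then an absolutely convergent product of the $p$-adic densities of solutions, and $\mathfrak J_{\bb c}$ is the real density of solutions. These are non-negative. They are positive under (i) and (ii), by Hensel's lemma and the implicit function theorem. Conditions (i) and (ii) also ensure that $\Psi_{\bb c}(\bb0)I_{\bb c}(\bb0)>0$, since $\Psi_{\bb c}(\bb0)$ is a product of positive local factors, almost all equal to $1-p^{-n}$.
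\end{proof}

\section{Proof of Theorems~\ref{thm:main} and~\ref{thm:powers}}\label{s:proofs}

Theorem~\ref{thm:powers} is the case $R_0=R$, $\cc S=\varnothing$, $q_0=1$, $\cc B=[-1,1]^n$ of Proposition~\ref{prop:count}. We take $\cc K=\prod_i\cc K_i$ in part (i) and $\cc K=\{(1,\ldots,1)\}$ in part (ii). We turn to Theorem~\ref{thm:main}.

\subsection{Preparations}\label{s:prep}
Make a rational linear change of variables so that a maximal linearly independent set of the linear $G_\nu$ occurs among the coordinates. For these coordinates let $m_i$ be the corresponding $\mu_\nu$, and let $m_i=1$ for the other $i\leq n$. Call the remaining boundary forms $f_{R_0+1},\ldots,f_R$, and their multiplicities $m_{n+1},\ldots,m_{n'}$. Scale all forms to have integer coefficients. The linear $f_j$ involve only variables with $m_i\geq2$, so we are in the situation of \S\ref{s:circle}, and the exponent $a$ there agrees with \eqref{eq:a}. The normal crossings assumption implies the following.
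\begin{quote}
$(*)$ Let $I\subset\{i\leq n:m_i\geq2\}$. If $\bb x\in\overline\Q^n$ is non-zero, $\bb f(\bb x)=\bb0$ and $x_i=0$ for $i\in I$, then the matrix $(\partial f_j/\partial x_i)_{j\leq R,\,i\notin I}$ has rank $R$ at $\bb x$.
\end{quote}

We claim that $h(\bb f)\geq(n-R)/2$. Let $G$ be a non-trivial combination of the $f_j$ of degree $\delta$ that lies in an ideal with $r$ generators as in the definition of $h$, and suppose that $2r+R<n$. If $\delta\geq2$ then $G=\sum_{l\leq r}g_lg_l'$ with forms of positive degree. The $g_l$, $g_l'$ and $f_j$ have a common non-zero zero, at which $\nabla G=\bb0$. This contradicts $(*)$ with $I=\varnothing$. If $\delta=1$, the set $I$ of variables that occur in $G$ has at most $r$ elements. There is a non-zero zero of $\bb f$ with $x_i=0$ for $i\in I$, and $(*)$ is again contradicted. This proves the claim. For large enough $C_d$ we may therefore apply Proposition~\ref{prop:count}, even after setting up to $dR$ of the variables with $m_i=1$ equal to zero.

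A point of $X(\Q)$ is represented by two primitive vectors $\pm\bb x$, and $H(\bb x)=\prod_v\|\bb x\|_v$. Here $\|\cdot\|_v$ is a positive continuous homogeneous function on the punctured cone over $X(\Q_v)$. Choose a finite set of primes $\cc S'\supset\cc S$ so large that every $p\notin\cc S'$ satisfies the following:
\begin{itemize}
\item $p>m$, and $(*)$ holds over $\overline{\mathbb F}_p$;
\item $\|\cdot\|_p$ is the maximum norm;
\item the intersection multiplicities of a primitive $\bb x$ with the boundary are the $p$-adic valuations of the relevant $x_i$ and $f_j(\bb x)$.
\end{itemize}
We use \S\ref{s:circle} with $\cc S'$ in place of $\cc S$, and with $\cc K=\prod_i\cc K_i$. For $p\in\cc S'$ the set $X_p$ is open and closed in $X(\Q_p)$, because the conditions that define it depend only on the reduction modulo $p^m$. So the Campana conditions at the primes in $\cc S'$ depend only on the class of $\bb x$ modulo a suitable $q_0$ composed of these primes.

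\subsection{The asymptotic formula}
We first discard the points at which a coordinate with $m_i=1$ vanishes. Let $I\neq\varnothing$ be the set of these coordinates. If $|I|\leq dR$, Proposition~\ref{prop:count} shows that there are $O(B^{a-|I|})$ such points. If $|I|>dR$, the trivial bound $O(B^{a_0-|I|})$ is $O(B^{a-1})$.

Fix a class modulo $q_0$ that satisfies the Campana conditions at $\cc S'$. Let $\tau_B$ be the measure on $\R^n$ that gives mass $B^{-a}$ to $\bb x/B$ for each primitive $\bb x$ in this class that has non-zero coordinates and represents a Campana point outside the boundary. By Proposition~\ref{prop:count} and scaling, $\tau_B(\cc B')$ converges as $B\to\infty$ for every bounded box $\cc B'$ with non-empty interior. Hence $\tau_B$ converges vaguely to a locally finite measure $\tau$ on the real cone over $X$, and $\tau(t\cc E)=t^a\tau(\cc E)$ for $t>0$.

The set $\{\|\bb x\|_\infty=1\}$ has infinitely many disjoint dilates of comparable measure inside a compact set, so it is $\tau$-null. Therefore $\tau_B(\{\|\bb x\|_\infty\leq t\})$ converges for every $t>0$. Given $\epsilon>0$, we may take $q_0$ so divisible that $\prod_{p\in\cc S'}\|\bb x\|_p$ is constant on each class up to a factor $1+\epsilon$. Summing over the classes shows that the upper and lower limits of $B^{-a}\cc N(B)$ are finite and differ by a factor of at most $(1+\epsilon)^{2a}$. Thus $B^{-a}\cc N(B)$ tends to a limit $\mathfrak c\geq0$.

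\subsection{Local densities}
Assume that every $X_v$ is non-empty, and prescribe non-empty open subsets of $X_v$ at finitely many places. We may enlarge $\cc S'$ to contain the finite places among them. We shall find $\gg B^a$ Campana points of height at most $B$ in these open sets. This gives both $\mathfrak c>0$ and the density statement.

For each $v\in\cc S'\cup\{\infty\}$ choose a point of $X_v$, lying in the prescribed set if there is one, at which all coordinates and all boundary forms are non-zero. This is possible because $X$ is smooth and geometrically irreducible, and is not contained in any of the corresponding hypersurfaces. Represent the point by a vector $\bb x^{(v)}$ that is primitive if $v$ is finite and has $|\bb x^{(v)}|<1$ if $v=\infty$. Extend it by $x^{(v)}_{n+j}=f_{R_0+j}(\bb x^{(v)})$.

Take a small box $\cc B$ with $\bb x^{(\infty)}$ in its interior. Take a class $\bb y$ modulo $q_0$ that agrees with each $\bb x^{(p)}$ to high precision, where $q_0$ is composed of primes in $\cc S'$. Every solution counted by $\cc N_{\cc K}(B)$ is then a Campana point in the prescribed sets, of height $O(B)$. It suffices to find one $\bb c\in\cc K$ that satisfies (i) and (ii) in Proposition~\ref{prop:count}.

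If $m_i=1$, put $c_i=\sgn(x_i^{(\infty)})$. If $m_i\geq2$, put
\[
c_i=\sgn(x_i^{(\infty)})\,\ell_i^{m_i+1}\prod_{p\in\cc S'}p^{\nu_{i,p}},\qquad0\leq\nu_{i,p}<m_i,\qquad\nu_{i,p}\equiv v_p(x_i^{(p)})\pmod{m_i},
\]
where the $\ell_i$ are distinct primes outside $\cc S'$. Then $c_i\in\cc K_i$. Since $\ell_i^{m_i+1}$ equals $\ell_i$ up to an $m_i$-th power, Dirichlet's theorem lets us choose $\ell_i$ so that $x_i^{(p)}/c_i$ is an $m_i$-th power in $\Z_p$ for all $p\in\cc S'$. This gives solutions at $\infty$ and at the primes in $\cc S'$. They are non-singular, because $X$ is smooth and no coordinate vanishes.

Finally let $p\notin\cc S'$, so that $p$ divides at most one $c_i$. Put $u_i=0$ if $i>n$ or if $p\mid c_i$. At least $n-1$ variables remain, and the congruences $\bb F(\bb x_{\bb c}(\bb u))\equiv\bb0\pmod p$ have total degree at most $Rdm<n-1$. By the Chevalley--Warning theorem they have a non-trivial solution. The vector $(x_1,\ldots,x_n)$ is then a non-zero zero of $\bb f$ modulo $p$. Let
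\[
I=\{i\leq n:m_i\geq2,\ p\mid x_i\}.
\]
For $i\in[n]\setminus I$ the derivative $m_ic_iu_i^{m_i-1}$ is a unit modulo $p$. So $(*)$ shows that the solution is non-singular, and Hensel's lemma lifts it to $\Z_p$. This verifies (ii) and completes the proof of Theorem~\ref{thm:main}. \qed

\begin{proof}[Proof of Corollary~\ref{cor:degree}]
Replace the ambient space by the linear span $\PP^{n-1}$ of $X$. Then $X$ has codimension less than $\Delta$. By Bertram, Ein and Lazarsfeld \cite[Cor.~3]{BEL}, a smooth variety in $\PP^{n-1}$ with $2\deg X\operatorname{codim}X\leq n-1$ is a complete intersection. This applies when $n_0$ is large. The equations can be taken over $\Q$, and they have degrees between $2$ and $\Delta$. There are at most $\Delta$ forms $G_\nu$, each of degree at most $\Delta$. Hence Theorem~\ref{thm:main} applies with $d=\Delta$ and $R\leq2\Delta$, and $a>0$ by \eqref{eq:a}.
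\end{proof}

\begin{thebibliography}{BBKOPW}

\bibitem[BBKOPW]{BBKOPW} F. Balestrieri, J. Brandes, M. Kaesberg, J. Ortmann, M. Pieropan and R. Winter, \emph{Campana points on diagonal hypersurfaces}, in: Women in Numbers Europe IV, Springer, 2024; arXiv:2302.08164.

\bibitem[BEL]{BEL} A. Bertram, L. Ein and R. Lazarsfeld, \emph{Vanishing theorems, a theorem of Severi, and the equations defining projective varieties}, J. Amer. Math. Soc. \textbf{4} (1991), 587--602.

\bibitem[BDE]{BDE} A. Bik, J. Draisma and R. H. Eggermont, \emph{Polynomials and tensors of bounded strength}, Commun. Contemp. Math. \textbf{21} (2019).

\bibitem[Bir]{Bir} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. Ser. A \textbf{265} (1962), 245--263.

\bibitem[Bou]{Bou} J. Bourgain, \emph{On the Vinogradov mean value}, Proc. Steklov Inst. Math. \textbf{296} (2017), 30--40.

\bibitem[BDG]{BDG} J. Bourgain, C. Demeter and L. Guth, \emph{Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three}, Ann. of Math. \textbf{184} (2016), 633--682.

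\bibitem[Bro]{Bro} T. D. Browning, \emph{Quantitative arithmetic of projective varieties}, Progr. Math. 277, Birkh\"auser, 2009.

\bibitem[BHB]{BHB} T. D. Browning and D. R. Heath-Brown, \emph{Forms in many variables and differing degrees}, J. Eur. Math. Soc. \textbf{19} (2017), 357--394.

\bibitem[BY]{BY} T. D. Browning and S. Yamagishi, \emph{Arithmetic of higher-dimensional orbifolds and a mixed Waring problem}, Math. Z. \textbf{299} (2021), 1071--1101.

\bibitem[Cam]{Mul} \emph{Campana points on multihomogeneous diagonal hypersurfaces}, preprint (2026), arXiv:2612.32807.

\bibitem[CLTT]{CLTT} D. Chow, D. Loughran, R. Takloo-Bighash and S. Tanimoto, \emph{Campana points on wonderful compactifications}, arXiv:2403.14433.

\bibitem[CMo]{CMo} A. Cohen and G. Moshkovitz, \emph{Partition and analytic rank are equivalent over large fields}, Duke Math. J. \textbf{172} (2023); arXiv:2102.10509.

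\bibitem[CMa]{CMa} B. Cook and \'A. Magyar, \emph{Diophantine equations in the primes}, Invent. Math. \textbf{198} (2014), 701--737.

\bibitem[DS]{DS} K. Destagnol and E. Sofos, \emph{Averages of arithmetic functions over polynomials in many variables}, arXiv:2409.18116.

\bibitem[DW]{DW} Y. Diao and L. Wurzinger, \emph{Forms and polynomial covers in many variables}, arXiv:2611.33114.

\bibitem[Die]{Die} R. Dietmann, \emph{Weyl's inequality and systems of forms}, Q. J. Math. \textbf{66} (2015), 97--110.

\bibitem[DK]{DK} J. Draisma and T. Karam, \emph{On subtensors of high partition rank}, arXiv:2303.03485.

\bibitem[GK]{GK} W. T. Gowers and T. Karam, \emph{Equidistribution of high-rank polynomials with variables restricted to subsets of $\mathbb F_p$}, arXiv:2209.04932.

\bibitem[Kar]{Kar} T. Karam, \emph{High-rank subtensors of high-rank tensors}, arXiv:2207.08030.

\bibitem[PS]{PS} M. Pieropan and D. Schindler, \emph{Hyperbola method on toric varieties}, arXiv:2001.09815.

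\bibitem[PSTV]{PSTV} M. Pieropan, A. Smeets, S. Tanimoto and A. V\'arilly-Alvarado, \emph{Campana points of bounded height on vector group compactifications}, Proc. Lond. Math. Soc. \textbf{123} (2021), 57--101.

\bibitem[Sch]{Sch} D. Schindler, \emph{A variant of Weyl's inequality for systems of forms and applications}, in: Advances in the theory of numbers, Fields Inst. Commun. 77, 2015.

\bibitem[SS]{SS} D. Schindler and E. Sofos, \emph{Sarnak's saturation problem for complete intersections}, Mathematika \textbf{65} (2019), 1--56.

\bibitem[Schm]{Schm} W. M. Schmidt, \emph{The density of integer points on homogeneous varieties}, Acta Math. \textbf{154} (1985), 243--296.

\bibitem[Shu1]{Shu1} A. Shute, \emph{Sums of four squareful numbers}, preprint (2021).

\bibitem[Shu2]{Shu2} A. Shute, \emph{On the leading constant in the Manin-type conjecture for Campana points}, Acta Arith. \textbf{204} (2022).

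\bibitem[Str]{Str} S. Streeter, \emph{Campana points and powerful values of norm forms}, Math. Z. \textbf{301} (2022).

\bibitem[VV]{VV} K. Van Valckenborgh, \emph{Squareful numbers in hyperplanes}, Algebra Number Theory \textbf{6} (2012), 1019--1041.

\bibitem[Wan]{Wan} N. Wang, \emph{Birch-type results for homogeneous forms with friable coordinates}, arXiv:2612.19894.

\bibitem[Wei1]{Wei1} D. Wei, \emph{Weak approximation for Campana points on projective spaces}, arXiv:2610.05032.

\bibitem[Wei2]{Wei2} D. Wei, \emph{Campana points on quadrics with hyperplane boundary}, arXiv:2611.09148.

\bibitem[Woo]{Woo} T. D. Wooley, \emph{Nested efficient congruencing and relatives of Vinogradov's mean value theorem}, Proc. Lond. Math. Soc. \textbf{118} (2019), 942--1016.

\end{thebibliography}

\end{document}
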